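\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\title{Lens space surgeries and contractible 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\hfhat}{\widehat{\mathit{HF}}}
\newcommand{\hfkhat}{\widehat{\mathit{HFK}}}

\begin{document}

\begin{abstract}
We prove that an L-space homology sphere with vanishing $d$-invariant bounds a smooth contractible 4-manifold whenever one of its knots has an integral lens space surgery. Such a homology sphere is conjectured to be $S^3$, and this confirms the conjecture up to homology cobordism, for knots of every genus. It also follows that the trace of a positive integral lens space surgery on a knot in $S^3$ is diffeomorphic, after blowing up, to the trace of a Berge surgery. The main tool is a rational symplectic 4-manifold associated to a primitive Floer simple knot in a lens space, built from the contact structures that the knot supports in both orientations.
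\end{abstract}

\maketitle

\section{Introduction}

Berge \cite{berge} constructed integral lens space surgeries on doubly primitive knots in $S^3$, and his construction is expected to be the only one.

\begin{conjecture}\label{conj:berge}
Every integral lens space surgery on a knot in $S^3$ comes from Berge's construction.
\end{conjecture}

Greene \cite{greene-lens} showed that no other lens spaces occur. The knots themselves are understood only under extra hypotheses. Among the known cases are knots of tunnel number one \cite{lmp}, surgeries of slope at least $4g-1$ on knots of genus $g$ \cite{baker}, and, by recent work of Schmalian and Sivek \cite{schmalian-sivek}, knots of genus at most five; see also \cite{guo}.

Heegaard Floer homology places this in a larger problem, in which $S^3$ is replaced by an arbitrary L-space homology sphere. Rasmussen \cite{rasmussen}, Hedden \cite{hedden} and Tange \cite{tange} studied this problem, and their work suggests the following. It is a special case of the conjecture of Ozsv\'ath and Szab\'o that the only irreducible L-space homology spheres are $S^3$ and the Poincar\'e sphere.

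\begin{conjecture}\label{conj:sphere}
If a knot in an L-space homology sphere $\Sigma$ has an integral lens space surgery, then $\Sigma$ is $S^3$ or the Poincar\'e sphere with either orientation. In particular, if $d(\Sigma)=0$ then $\Sigma\cong S^3$.
\end{conjecture}

We do not settle either conjecture. We prove four-dimensional versions of Conjecture~\ref{conj:berge} and of the last assertion of Conjecture~\ref{conj:sphere}, with no hypothesis on the knot. After reversing orientation we may always take the slope to be positive.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be an L-space homology sphere with $d(\Sigma)=0$, and suppose that a positive integral surgery on $K\subset\Sigma$ is a lens space. Then $K$ is fibered, and the contact structure that it supports has a contractible Liouville filling. In particular, $\Sigma$ is smoothly homology cobordant to $S^3$.
\end{theorem}

Thus no homology cobordism invariant can distinguish such a $\Sigma$ from $S^3$. For the next statement, let $X_p(K)$ denote the trace of $p$-surgery on $K\subset S^3$, and let $P_L$ denote the canonical negative definite linear plumbing bounded by an oriented lens space $L$.

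\begin{corollary}\label{cor:trace}
Suppose that $L=S^3_p(K)$ is a lens space for some integer $p\geq2$, and let $n=b_2(P_L)$. Then
\[ X_p(K)\,\#\,(n+1)\CPbar\;\cong\;P_L\,\#\,\CP\,\#\,\CPbar. \]
Consequently there is a Berge knot $K_0$ such that $X_p(K)\#(n+1)\CPbar$ and $X_p(K_0)\#(n+1)\CPbar$ are diffeomorphic.
\end{corollary}

General stabilization theorems give statements of this kind when summands of both signs are allowed. They say nothing about blowing up alone, which preserves the information in the Seiberg--Witten invariants.

Our construction also applies to knots with no homology sphere surgery. Baker, Grigsby and Hedden \cite{bgh} conjectured that every Floer simple knot in a lens space is simple, which would imply Conjecture~\ref{conj:berge}. We obtain the following restriction on the fibrations of such knots.

\begin{theorem}\label{thm:cover}
Let $L$ be a lens space of order $p\geq2$, and let $K^*\subset L$ be a Floer simple knot generating $H_1(L)$. Then $L\setminus K^*$ fibers over the circle, and there is a proper map $L\setminus K^*\to\C$ whose restriction to every fiber is a branched cover of degree $p$.
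\end{theorem}

This is of interest when the genus is large compared with $p$. The genus of a simple knot can grow quadratically in $p$.

\subsection*{Outline of the proof}

Suppose that $L=\Sigma_p(K)$ is a lens space, with $p>0$, and let $T$ be the 2-handle cobordism from $\Sigma$ to $L$. Greene's work is based on the intersection form of
\begin{equation}\label{eq:V}
V=P_L\cup_L(-T),
\end{equation}
a simply connected, negative definite 4-manifold with boundary $\Sigma$. Our key result says that the diagonal part of this form can be blown down.

\begin{theorem}\label{thm:spheres}
Let $K$ be a knot of genus $g$ in an L-space homology sphere $\Sigma$, and suppose that $\Sigma_p(K)$ is a lens space for some integer $p\geq\max(2,2g)$. Let $\pm E_1,\dots,\pm E_k$ be the classes of square $-1$ in $H_2(V)$. Then $K$ is fibered, and $V$ has a symplectic form for which
\begin{enumerate}
\item $V$ is a strong filling of the contact structure supported by $K$, and
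\item the classes $E_1,\dots,E_k$ are represented, up to sign, by pairwise disjoint embedded symplectic spheres.
\end{enumerate}
\end{theorem}

There is no assumption on $d(\Sigma)$ here. For example, if the form of $V$ is $-E_8\oplus\langle-1\rangle^k$, then $\Sigma$ bounds a simply connected manifold with form $-E_8$, as the Poincar\'e sphere does. We now deduce the first two results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:genus} below, the form of $V$ is diagonal and $p>2g$. If $p=1$ then $K$ is unknotted and $\Sigma\cong S^3$, which is filled by the ball. Otherwise we blow down the spheres given by Theorem~\ref{thm:spheres}. The result is a simply connected strong filling $B$ with $H_2(B)=0$ and connected boundary, so $B$ is contractible. Since $H^2(B,\partial B;\R)=0$, the Liouville form near $\partial B$ extends to a primitive of the symplectic form on all of $B$.
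\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trace}]
When $\Sigma=S^3$, the filling $B$ above is a 4-ball \cite{gromov,mcduff}. Hence
\[ X_p(K)\#(n+1)\CPbar\;\cong\;V\cup_{S^3}T\;=\;P_L\cup_L(-T)\cup_{S^3}T. \]
The double $(-T)\cup T$ is obtained from $L\times[0,1]$ by surgery on a circle, namely the dual knot in $L\times\{\frac12\}$. So the right side is a surgery on a circle in the simply connected manifold $P_L$, and is either $P_L\#(S^2\times S^2)$ or $P_L\#\CP\#\CPbar$. If $P_L$ is spin then it is the latter, because its form is odd. If $P_L$ is not spin then the two are diffeomorphic \cite[\S5.2]{gompf-stipsicz}. The answer depends only on $L$, and Greene \cite{greene-lens} provides a Berge knot $K_0$ with $S^3_p(K_0)\cong L$.
\end{proof}

To prove Theorem~\ref{thm:spheres}, we regard the dual knot $K^*\subset L$ as the binding of a rational open book. It supports one contact structure on $L$ and another on $-L$. Both are tight because $K^*$ is Floer simple, and so both are Stein fillable. We join the two fillings by a symplectic cobordism with two concave ends, obtaining a closed symplectic manifold $Z\supset V$. This contains a symplectic sphere of square zero, and it is rational.

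The pages of the open book close up in $Z$ to a circle of holomorphic curves of square $p$, whose union separates $Z$. One complementary region is the interior of $V$. Seiberg--Witten theory represents each $E_i$, up to sign, by a holomorphic curve in $Z$. Positivity of intersections prevents this curve from meeting any page, and inside $V$ it is then forced to be an embedded sphere. Theorem~\ref{thm:cover} comes from restricting the ruling of $Z$ to the pages.

\begin{remark}
Several ingredients have precedents. The cobordism with two concave ends is a version, for rational open books, of a handle attachment of Gay \cite{gay}; compare the symplectic hats of Etnyre and Golla \cite{etnyre-golla}. Li, Mak and Yasui \cite{lmy} constrain fillings using caps on which the first Chern class is positive in a suitable sense. Conway, Etnyre and Tosun \cite{cet} relate fillings of positive contact surgeries in $S^3$ to disks in blown-up balls, and for $\Sigma=S^3$ the spheres of Theorem~\ref{thm:spheres} can be obtained in the same way from the classification of fillings of $S^3$. For an unknown $\Sigma$ there is no such classification, and the filling of $-L$ takes its place.
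\end{remark}

\begin{remark}
We do not know whether the filling in Theorem~\ref{thm:main} must be a ball. For irreducible $\Sigma$, Conway and Tosun \cite{conway-tosun} show that it is a ball if it is of Mazur type.
\end{remark}

\subsection*{Organization}

Section~\ref{sec:background} collects the input from Heegaard Floer homology and contact geometry. In Section~\ref{sec:surface} we construct $Z$ and prove Theorems~\ref{thm:spheres} and~\ref{thm:cover}.

\section{Background on Floer simple knots}\label{sec:background}

Floer homology is taken over $\Z/2\Z$. A rational homology sphere $Y$ is an \emph{L-space} if $\dim\hfhat(Y)=|H_1(Y)|$, and a knot in an L-space $Y$ is \emph{Floer simple} if its group $\hfkhat$ has this same dimension.

We need two facts about correction terms. First, if $X$ is a simply connected, negative definite 4-manifold bounded by a rational homology sphere $Y$, then every $\mathrm{Spin}^c$ structure $\mathfrak s$ on $X$ satisfies
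\begin{equation}\label{eq:d-inequality}
c_1(\mathfrak s)^2+b_2(X)\leq4d(Y,\mathfrak s|_Y)
\end{equation}
by \cite[Theorem~9.6]{osz-absolute}. The second is the surgery formula below. Its original proofs are written for $S^3$ and apply to any L-space homology sphere; see \cite{rasmussen,tange}.

\begin{theorem}[\cite{osz-lens,osz-rational}]\label{thm:surgery}
Let $K$ be a knot of genus $g$ in an L-space homology sphere $\Sigma$, and suppose that $\Sigma_p(K)$ is an L-space for some integer $p>0$. The torsion coefficients $t_i$, $i\geq0$, of its Alexander polynomial are nonnegative, and $t_i=0$ if and only if $i\geq g$. If $\mathfrak s$ is a $\mathrm{Spin}^c$ structure on the surgery cobordism whose first Chern class evaluates to $\pm(p-2i)$ on a generator of $H_2$, with $0\leq i\leq p/2$, then
\[ 4d(\Sigma_p(K),\mathfrak s)=4d(\Sigma)+\frac{(p-2i)^2}{p}-1-8t_i. \]
\end{theorem}

The next lemma is Greene's genus bound \cite{greene-cabling}. We include his argument to show that it applies in our setting.

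\begin{lemma}\label{lem:genus}
Under the hypotheses of Theorem~\ref{thm:main}, the intersection form of $V$ is diagonal, and the slope $p$ and genus $g$ satisfy $p>2g$.
\end{lemma}

\begin{proof}
Write $n=b_2(P_L)$. By \eqref{eq:d-inequality}, every characteristic class $c$ on $V$ has $c^2+n+1\leq0$. Elkies's theorem \cite{elkies} then gives a basis $e_0,\dots,e_n$ of $H_2(V)$ with $e_i\cdot e_j=-\delta_{ij}$. Let $\sigma=\sum\sigma_je_j$ generate $H_2(-T)$, and choose signs so that all $\sigma_j\geq0$. Then $\sum\sigma_j^2=p$, so $s=\sum\sigma_j$ satisfies $0<s\leq p$ and $s\equiv p\pmod2$.

Let $\mathfrak s$ be the $\mathrm{Spin}^c$ structure whose Chern class $c$ has $c(e_j)=1$ for all $j$. The orthogonal splitting $H_2(V;\Q)=H_2(P_L;\Q)\oplus\Q\sigma$ gives
\[ -(n+1)=(c|_{P_L})^2-\frac{s^2}{p}. \]
Applying \eqref{eq:d-inequality} to $P_L$, we get $4d(L,\mathfrak s)\geq s^2/p-1$. Theorem~\ref{thm:surgery} now says that $t_i=0$ for $i=(p-s)/2$, and therefore $2g\leq p-s<p$.
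\end{proof}

\begin{theorem}[\cite{rasmussen,hedden}]\label{thm:simple}
Let $K$ be a knot of genus $g$ in an L-space homology sphere $\Sigma$. If $L=\Sigma_p(K)$ is a lens space for some positive integer $p\geq2g$, then the dual knot $K^*\subset L$ is Floer simple.
\end{theorem}

The dual knot is also \emph{primitive}, meaning that it generates $H_1(L)$.

If the exterior of a knot in a rational homology sphere fibers over the circle, then the knot is the binding of a \emph{rational open book}. This \emph{supports} a positive contact structure $\ker\alpha$ if $\alpha$ is positive on the binding and $d\alpha$ is a positive area form on the pages. The supported contact structure exists and is unique up to isotopy \cite{bev}.

\begin{proposition}\label{prop:fillable}
Let $K^*$ be a primitive Floer simple knot in a lens space $L$ of order $p\geq2$. Then its exterior $M$ fibers over the circle. The fiber has connected boundary, which meets the meridian $p$ times. The contact structures supported by $K^*$ on $L$ and on $-L$ are filled by Stein structures on $P_L$ and $P_{-L}$, respectively.
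\end{proposition}

\begin{proof}
Since $K^*$ is primitive, $H_1(M,\partial M)=0$. Thus $H_1(M)\cong\Z$, this group is generated by $H_1(\partial M)$, and the meridian is $p$ times a generator. The manifold $M$ is irreducible because $K^*$ does not lie in a ball. Each Alexander grading of $\hfkhat(L,K^*)$ belongs to a single $\mathrm{Spin}^c$ structure on $L$, so it has dimension at most one. In particular the top grading has dimension one, and $M$ is fibered \cite{ni,ni-wu}. The description of the boundary of the fiber follows from that of $H_1(M)$.

Hedden and Plamenevskaya \cite[Theorem~1]{hedden-plamenevskaya} proved that the contact invariant of the supported structure on $L$ is the image in $\hfhat(-L)$ of the generator of the homology of the lowest nontrivial level of the knot filtration. For a Floer simple knot the spectral sequence of this filtration collapses, so the image is nonzero and the contact structure is tight \cite{osz-contact}. The knot $K^*$ is Floer simple in $-L$ as well, so the same holds there. Finally, every tight contact structure on a lens space is induced, up to isotopy, by a Stein structure on its linear plumbing \cite{giroux,honda}.
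\end{proof}

\section{Rational surfaces from knots in lens spaces}\label{sec:surface}

Throughout this section $K^*\subset L$ is as in Proposition~\ref{prop:fillable}. Let $\theta\colon M\to\R/\Z$ be the fibration of its exterior, with fibers oriented so that $d\theta$ followed by the fiber orientation orients $M$. Choose coordinates
\[ (x,\psi,\theta)\in(1-\epsilon,1]\times(\R/\Z)^2 \]
on a collar of $\partial M$, with $dx\wedge d\psi$ positive on the fibers. As in \cite{thurston-winkelnkemper}, there is a 1-form $\beta$ on $M$ which equals $x\,d\psi$ near $\partial M$ and has $d\beta>0$ on every fiber.

The meridian of $K^*$ is a class $\mu=p\,\partial_\theta+a\,\partial_\psi$ with $\gcd(a,p)=1$. We complete it to a basis by choosing
\[ m=p'\partial_\theta+a'\partial_\psi,\qquad ap'-a'p=1,\quad 0<p'<p. \]
When $K^*$ is dual to $p$-surgery on a knot $K$ in a homology sphere $\Sigma$, we choose $\psi$ so that $\partial_\theta$ is the meridian of $K$. Then $a=p'=1$, $a'=0$ and $m=\partial_\theta$. We call this \emph{the surgery case}.

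Extend the collar to all $x\geq1$, obtaining an open manifold $\widehat M$. The form
\[ \omega=ds\wedge d\theta+d\beta \]
is symplectic on $\R_s\times\widehat M$. Where $x\geq1$ it equals $ds\wedge d\theta+dx\wedge d\psi$, so it is toric with moment map $(x,s)$. The circle actions in the directions $\mu$ and $m$ have Hamiltonians
\[ h=ax+ps,\qquad \ell=a'x+p's, \]
and we have
\begin{equation}\label{eq:inverse}
x=p'h-p\ell,\qquad s=a\ell-a'h.
\end{equation}

Fix $R>|a|/p$ so large that $\beta+t\,d\theta$ is a positive contact form on $M$ for all $t\geq R$, and a negative one for all $t\leq-R$. Choose smooth functions $u_\pm\colon[1,2]\to\R$ with
\begin{equation}\label{eq:u}
u_\pm=\mp R\ \text{ near }x=1,\qquad u_\pm(2)=-\frac{2a}{p},\qquad \pm\frac{d}{dx}\left(\frac{u_\pm}{x}\right)>0.
\end{equation}
Then $|u_\pm|\leq2R$. Fix $\kappa>4R$ and $N>p'\kappa+3$. Let $\Delta$ be the set of points $(x,s)$ satisfying
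\[ x\geq1,\qquad |h|\leq p\kappa,\qquad \ell\geq-N, \]
and also
\[ -\kappa+u_-(x)\leq s\leq\kappa+u_+(x)\quad\text{if }x\leq2. \]
The graphs $s=\pm\kappa+u_\pm(x)$ are disjoint, and they end transversely on the parallel edges $h=\pm p\kappa$ at $x=2$. The edge $\ell=-N$ joins these two edges and lies in $x>3$. Define
\[ Z_0=\big([-\kappa+R,\kappa-R]\times M\big)\cup\big(\Delta\times(\R/\Z)^2\big)/\!\sim, \]
where we collapse the $\mu$-circles over the edges $h=\pm p\kappa$ and the $m$-circles over the edge $\ell=-N$. This is a symplectic cut \cite{lerman}. Since $\mu$ and $m$ form a basis, $Z_0$ is a smooth compact symplectic manifold. It has two boundary components $Y_-$ and $Y_+$, containing the preimages of the lower and upper graphs. Each is the Dehn filling $M(\mu)=L$.

\begin{lemma}\label{lem:concave}
Both boundary components of $Z_0$ are concave. The contact structures on $Y_-$ and $Y_+$ are those supported by $K^*$ on $L$ and on $-L$, respectively.
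\end{lemma}

\begin{proof}
Consider the primitives $\nu_\pm=\beta+(s\mp\kappa)\,d\theta$ of $\omega$. The function $\nu_\pm(\mu)=h\mp p\kappa$ vanishes on the edge that meets $Y_\pm$, so $\nu_\pm$ descends to a smooth form near $Y_\pm$.

Over $M$, the form $\nu_\pm$ restricts on $Y_\pm$ to $\beta\mp R\,d\theta$. By the choice of $R$, its Liouville field has positive $s$-component along $Y_-$ and negative $s$-component along $Y_+$. Over $\Delta$ the Liouville field is $x\partial_x+(s\mp\kappa)\partial_s$, which is transverse to the corresponding graph by \eqref{eq:u}. So both fields point into $Z_0$. The induced contact form is positive on $Y_-$ and negative on $Y_+$, with respect to the orientation of $L$.

In both cases its differential restricts to $d\beta$ or $dx\wedge d\psi$ on the pages. It is positive on the binding, oriented as the boundary of a page, because $\nu_\pm(\partial_\psi)=x>0$.
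\end{proof}

By Proposition~\ref{prop:fillable} we can glue Stein fillings to both ends, after rescaling the fillings and inserting pieces of symplectization. This produces a closed symplectic manifold
\[ Z=P_L\cup_{Y_-}Z_0\cup_{Y_+}P_{-L}. \]
Let $f\subset Z$ be the symplectic sphere over the edge $\ell=-N$.

\begin{lemma}\label{lem:rational}
The sphere $f$ has square zero, and $Z$ is a rational symplectic 4-manifold. In particular $b_1(Z)=0$ and $b^+(Z)=1$.
\end{lemma}

\begin{proof}
Fix one $\mu$-circle in $(\R/\Z)^2$. Its product with a nearby parallel segment $\ell=-N+\delta$ is a push-off of $f$ which is disjoint from $f$. So $f\cdot f=0$.

Sweep $\Delta$ from its lower graph to its upper graph by arcs running from $x=1$ to the collapsed edges. The corresponding hypersurfaces are Dehn fillings of $M$. They change only when the arc passes one of the two ends of the edge $\ell=-N$. There the local model is $|z_1|^2-|z_2|^2$ on $\C^2$, so a 2-handle is attached. The first handle changes the filling slope from $\mu$ to $m$, and the second changes it back. Both plumbings are simply connected, so $Z$ is simply connected. By McDuff's theorem \cite{mcduff}, a closed simply connected symplectic 4-manifold containing a symplectic sphere of square zero is rational.
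\end{proof}

Next we close up the pages. Let $q\in Z$ be the point over the corner $h=p\kappa$, $\ell=-N$. By \eqref{eq:inverse}, this corner is the unique maximum of $x$ on $\Delta$. Near $q$ we have Darboux coordinates $z_j=|z_j|e^{2\pi i\phi_j}$ given by
\[ \pi|z_1|^2=\ell+N,\quad \phi_1=a\theta-p\psi,\qquad \pi|z_2|^2=p\kappa-h,\quad \phi_2=a'\theta-p'\psi. \]
In these coordinates $f=\{z_1=0\}$ and $\theta=p'\phi_1-p\phi_2$.

Choose a graph $s=w(x)$ running through the interior of $\Delta$ from $(1,0)$ to this corner. We ask that $w=0$ on $[1,2]$, and that near the corner the graph is the curve $|z_1|^{p'}=|z_2|^p$; the latter is a graph because $x$ is strictly monotone along it. In the surgery case the corner lies at $s=-N$, and we also arrange that $w'\leq0$, with $w'<0$ just before the corner.

Let $H\subset Z$ be the union of $\{0\}\times M$ with the preimage of this graph. Then $H\setminus\{q\}$ is a smooth hypersurface diffeomorphic to $L\setminus K^*$. For $\tau\in\R/\Z$, let $C_\tau$ be the closure of its page $\theta=\tau$. Away from $q$ this is a smooth symplectic surface, since $\omega$ restricts to it as $d\beta$ or $dx\wedge d\psi$. Near $q$ it is the complex curve
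\begin{equation}\label{eq:local}
z_1^{p'}=e^{2\pi i\tau}z_2^p.
\end{equation}
The curves $C_\tau$ meet one another, and meet $f$, only at $q$. Writing $C$ for their common homology class, we read off from \eqref{eq:local} that
\begin{equation}\label{eq:intersections}
C\cdot f=p,\qquad C\cdot C=pp'.
\end{equation}

The complement $Z\setminus H$ has two components, $Z_-\supset P_L$ and $Z_+\supset P_{-L}$.

\begin{lemma}\label{lem:sides}
The symplectic form is exact on $Z_+$. In the surgery case, $Z_-$ is an increasing union of compact submanifolds $V_\delta$, $\delta\to0^+$. Each $V_\delta$ is a deformation retract of $Z_-$, is diffeomorphic to the manifold $V$ of \eqref{eq:V}, and is a strong filling of the contact structure on $\Sigma$ supported by $K$.
\end{lemma}

\begin{proof}
The part of $\Delta$ above the graph of $w$ contains neither end of the edge $\ell=-N$. Thus $Z_+$ is the Stein domain $P_{-L}$ with an open collar attached, and the symplectic form is exact there.

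In the surgery case, for small $\delta>0$, the graph $s=w(x)-\delta$ runs through the interior of $\Delta$ until it meets the edge $s=-N$ transversely. Its preimage, together with $\{-\delta\}\times M$, is a smooth hypersurface $M(m)=\Sigma$. Let $V_\delta$ be the region below it. These regions exhaust $Z_-$ and differ from one another by collars. By the sweep in Lemma~\ref{lem:rational}, $V_\delta$ is obtained from $P_L$ by attaching a 2-handle along $K^*$ with framing $m$, so $V_\delta\cong V$.

The primitive $\nu=\beta+(s+N)\,d\theta$ has $\nu(m)=0$ on the edge $s=-N$, so it is smooth near $\partial V_\delta$. Its Liouville field points out of $V_\delta$ over $M$, because $N-\delta\geq R$. The same holds over $\Delta$, because $(w(x)-\delta+N)/x$ has negative derivative. Exactly as in Lemma~\ref{lem:concave}, the induced contact form is supported by the open book on $M(m)$, whose binding is $K$.
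\end{proof}

\begin{lemma}\label{lem:J}
There is a compatible almost complex structure $J$ on $Z$ for which $f$ and all of the $C_\tau$ are holomorphic, and for which every other closed, connected, somewhere injective holomorphic curve $D$ satisfies
\begin{equation}\label{eq:index}
c_1(D)+g(D)-1\geq0,
\end{equation}
where $g(D)$ is the genus of its domain.
\end{lemma}

\begin{proof}
Take $J$ to be standard on a small closed Darboux ball $U$ about $q$. Away from $q$, the submanifolds $H$ and $f$ are disjoint. The tangent planes to the pages and to $f$ form a symplectic subbundle of $TZ$ along them. We choose $J$ to preserve this subbundle and its symplectic complement, and extend it over $Z$.

Now perturb $J$ generically on the complement of the closed set $A=H\cup f\cup U$. Every somewhere injective curve not contained in $A$ is then regular \cite{mcduff-salamon,wendl}, so its index $2(c_1(D)+g(D)-1)$ is nonnegative.

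A closed curve contained in $A$ cannot lie in $U$, where the symplectic form is exact. It therefore has an open subset in $f$ or in $H\setminus\{q\}$. In the second case this subset is tangent to $TH\cap JTH$, and so it lies locally in a page. By unique continuation, the curve is $f$ or some $C_\tau$.
\end{proof}

Our source of holomorphic curves is the following standard consequence of Taubes's work and the wall crossing formula. Call a homology class \emph{effective} if it is a sum, possibly empty, of classes of closed $J$-holomorphic curves. Let $\mathcal K$ denote the Poincar\'e dual of $-c_1$.

\begin{theorem}[\cite{taubes,li-liu}]\label{thm:taubes}
Let $(Z,\omega)$ be a closed symplectic 4-manifold with $b_1=0$ and $b^+=1$, and let $J$ be any compatible almost complex structure. If $E\in H_2(Z)$ satisfies $E\cdot E+c_1(E)\geq0$, then $E$ or $\mathcal K-E$ is effective.
\end{theorem}

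\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
The dual knot $K^*$ is primitive, and it is Floer simple by Theorem~\ref{thm:simple}. So $K$ is fibered by Proposition~\ref{prop:fillable}, and we are in the surgery case of the construction above. Fix $J$ as in Lemma~\ref{lem:J}.

Since $p'=1$, each $C_\tau$ is a smooth holomorphic curve of genus $g$ and square $p$. By positivity of intersections, every closed holomorphic curve has nonnegative intersection number with $C$. This number is zero exactly when the curve misses every $C_\tau$, that is, when it is disjoint from $H$. The adjunction formula gives
\begin{equation}\label{eq:canonical}
\mathcal K\cdot C=2g-2-p<0.
\end{equation}

Identify $H_2(V)$ with $H_2(Z_-)$ using Lemma~\ref{lem:sides}. This group injects into $H_2(Z)$ because its intersection form is definite. Let $E\in H_2(V)$ have square $-1$. Then $c_1(E)$ is odd, and after changing the sign of $E$ we have $E\cdot E+c_1(E)\geq0$. Also $E\cdot C=0$, since $Z_-$ is disjoint from $H$. By \eqref{eq:canonical} we have $(\mathcal K-E)\cdot C<0$, so $\mathcal K-E$ is not effective. Theorem~\ref{thm:taubes} therefore gives
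\[ E=\sum_j n_j[D_j], \]
where the $n_j$ are positive integers and the $D_j$ are distinct, connected, somewhere injective holomorphic curves.

Since $E\cdot C=0$, each $D_j$ has intersection number zero with $C$, and so it is disjoint from $H$. There are no closed holomorphic curves in the exact region $Z_+$. Hence every $D_j$ lies in $Z_-$.

Let $D$ be any closed, connected, somewhere injective holomorphic curve in $Z_-$. It has positive area, so its class is nonzero, and negative definiteness gives $D\cdot D\leq-1$. Let $\delta(D)\geq0$ be its count of singularities, which vanishes exactly when $D$ is embedded. The adjunction formula and \eqref{eq:index} give
\[ D\cdot D=2g(D)-2+c_1(D)+2\delta(D)\geq g(D)-1+2\delta(D). \]
It follows that $D$ is an embedded sphere of square $-1$. If $D'$ is a different such sphere, then $[D]+[D']$ also has positive area, so
\[ -2+2\,D\cdot D'=([D]+[D'])^2<0. \]
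Positivity of intersections now forces $D$ and $D'$ to be disjoint.

We conclude that $-1=E\cdot E=-\sum_jn_j^2$. Thus $E$ is represented by a single embedded holomorphic sphere in $Z_-$. The same $J$ works for all of $E_1,\dots,E_k$, and we have just seen that the resulting spheres are pairwise disjoint. Their union is compact, so it lies in the interior of some $V_\delta$. By Lemma~\ref{lem:sides}, this $V_\delta$ is the required filling.
\end{proof}

Finally, we return to an arbitrary primitive Floer simple knot.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The complement fibers by Proposition~\ref{prop:fillable}. Construct $Z$ and fix $J$ as in Lemma~\ref{lem:J}. Every somewhere injective holomorphic sphere has $c_1\geq1$. Indeed, this is \eqref{eq:index} for spheres other than $f$ and the $C_\tau$, and $c_1(f)=2$. If the pages have genus zero, then \eqref{eq:local}, \eqref{eq:intersections} and the adjunction formula give
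\[ c_1(C)=pp'+2-(p-1)(p'-1)=p+p'+1. \]

This is the only genericity needed for McDuff's description of the curves homologous to a holomorphic sphere of square zero \cite{mcduff,wendl}. They are the fibers of a Lefschetz fibration $\Pi\colon Z\to S^2$, each fiber being an embedded sphere or a union of two exceptional spheres. Identify $S^2$ with $\C\cup\{\infty\}$ so that $f=\Pi^{-1}(\infty)$.

Since $C\cdot f=p>0$, no $C_\tau$ is contained in a fiber. So $C_\tau$ meets each fiber in isolated points of positive multiplicity, and these intersections persist in nearby fibers. Hence $\Pi|_{C_\tau}$ is open and discrete. By Sto\"ilow's theorem it is a branched cover, and its degree is $p$. The only point of $H$ lying over $\infty$ is $q$. As $H$ is compact, the restriction
\[ \Pi\colon L\setminus K^*\cong H\setminus\{q\}\longrightarrow\C \]
is proper, and it is a branched cover of degree $p$ on every page.
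\end{proof}

\end{document}
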